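\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\UV}{\textnormal{\textsc{Unbalanced-Vertex}}}

\title{Near-Optimal Communication Lower Bounds for Contiguous\\
Envy-Free Cake Cutting with Additive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every sufficiently large fixed number of agents with additive valuations, finding a contiguous $\varepsilon$-envy-free allocation of a cake requires $\Omega\bigl(1/(\varepsilon\log(1/\varepsilon))\bigr)$ bits of communication.
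The bound holds for randomized protocols with any number of rounds, even when all densities lie between $1/2$ and $2$.
It is optimal up to the logarithmic factor, because the agents can announce their whole valuations to the required precision with $O(1/\varepsilon)$ bits.
Our proof uses the price-equalization idea of Kawase, Roy, and Sanpui to make a constant number of cuts solve a system of equations in privately held functions of one variable.
We then show that such systems can encode set disjointness with only a logarithmic loss.
We further show that finding a contiguous EF1 allocation of $m$ goods on a path requires $\Omega(m/\log m)$ bits, even for binary valuations.
Both bounds also hold for chores.
This solves the main open problem of Br\^anzei and Nisan (EC 2019), which was to show that some natural cake-cutting problem needs more than polylogarithmic communication in their model.
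\end{abstract}

\section{Introduction}\label{sec:intro}
When a resource is divided, each agent knows its own preferences and nobody knows all of them.
Some of this information must be exchanged before a fair outcome can be found.
We ask whether a well-designed protocol can do substantially better than asking every agent to reveal everything.

The standard setting for this question is a cake $[0,1]$ and $n$ agents, where agent $i$ privately holds an additive valuation $V_i$ with $V_i([0,1])=1$.
The task is to divide the whole cake into intervals $X_1,\ldots,X_n$, one per agent, such that
\[
 V_i(X_i)\ge V_i(X_j)-\varepsilon\qquad(i,j\in[n]).
\]
This is called a \emph{contiguous $\varepsilon$-envy-free allocation}, and one exists even for $\varepsilon=0$~\cite{Str80,Su99}.

Br\^anzei and Nisan~\cite{BN19} initiated the study of the communication complexity of such tasks, for a fixed number of agents with additive valuations of bounded density.
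They sorted fair division problems into three classes.
The \emph{easy} problems take a constant number of rounds of $O(\log(1/\varepsilon))$ bits, the \emph{medium} problems take $\operatorname{polylog}(1/\varepsilon)$ bits in total, and for the \emph{hard} problems no such protocol was known.
Their main open problem was to separate the hard class from the medium class.

Contiguous envy-freeness is a natural candidate for this separation, but it has turned out to be in the medium class for four agents~\cite{HR25} and for five~\cite{FHLT26,MS26}.
Polynomial lower bounds are known for communication when the valuations may be non-monotone~\cite{HR25}, and for \emph{queries} when they are additive~\cite{MS26}.
To our knowledge, no super-polylogarithmic communication lower bound was known for any fixed number of agents with additive, or even monotone, valuations.

\subsection{Our Results}
We separate the two classes, by nearly the largest possible margin.

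\begin{theorem}\label{thm:main}
There is a constant $n_0$ such that, for every fixed $n\ge n_0$, every randomized protocol that finds a contiguous $\varepsilon$-envy-free allocation for $n$ agents with additive valuations communicates
\[
 \Omega\Bigl(\frac{1}{\varepsilon\log(1/\varepsilon)}\Bigr)
\]
bits.
This holds even when all densities are piecewise constant with values in $[1/2,2]$, and even when the agents form two fixed groups and only the bits exchanged between the groups are counted.
\end{theorem}

A single round of $O(1/\varepsilon)$ bits per agent suffices (Lemma~\ref{lem:upper}).
Thus, interaction and randomization together save at most a factor of $O(\log(1/\varepsilon))$ over full revelation.
Since additive valuations are monotone, Theorem~\ref{thm:main} also answers, in the communication model, the question of Hollender and Rubinstein~\cite{HR25} whether a lower bound holds for some number of monotone agents.
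The constant $n_0$ that comes out of our proof is large, and we have not tried to optimize it.

The bound carries over to indivisible goods on a path.
There, a contiguous allocation that is envy-free up to $c$ goods (EF$c$) exists for every $c\ge1$~\cite{Iga23}, and for binary valuations it can be found after each agent announces its $m$ values.

\begin{theorem}\label{thm:discrete}
Fix $n\ge n_0$, and let $c=c(m)\ge1$ be an integer with $c=o(m)$.
Every randomized protocol that finds a contiguous EF$c$ allocation of $m$ goods on a path for $n$ agents with binary additive valuations communicates $\Omega\bigl((m/c)/\log(m/c)\bigr)$ bits.
In particular, EF1 requires $\Omega(m/\log m)$ bits.
\end{theorem}

Both theorems have counterparts for chores (Proposition~\ref{prop:chores}).

\subsection{Overview of the Reduction}
There are two obstacles.
First, a message may depend on an entire valuation, so instances that are hard for queries can be easy for communication.
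Second, a bounded density carries only $O(1/\varepsilon)$ relevant bits, and its integral is Lipschitz.
A nearly tight reduction must use nearly all of these bits, and it cannot afford the steep functions that would be needed to look up pointers.

We reach the cake through the main idea of Kawase, Roy, and Sanpui~\cite{KRS26}.
They attach a price to every piece and arrange that, net of prices, agent $i$ likes pieces $i$ and $\pi(i)$ best, where $\pi$ is one long cycle.
Adding up the envy constraints cancels the unknown assignment and shows that the prices are almost equal.
They use polynomially many agents, each with a very simple density.
We use constantly many agents and give them complicated densities.
This is possible because the contribution of a cut to the prices can be any nondecreasing $1$-Lipschitz function of its position, and \emph{only the two agents associated with that cut need to know the function}.
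In every approximately envy-free allocation, the displacements $z_1,\ldots,z_s$ of certain cuts then satisfy
\[
 z_u\approx\sum_{v\in[s]}A_{uv}\,g_v(z_v)\qquad(u\in[s]),
\]
where $A$ is a public integer matrix and each function $g_v$ is private.
We call this a \emph{ramp system}.

Most of the work goes into showing that ramp systems with one fixed matrix are hard.
We start from set disjointness and route one path per element through a random switching network of logarithmic depth.
The resulting flow always violates conservation somewhere, and finding a violation is as hard as deciding disjointness (Lemma~\ref{lem:flow}).
We draw the flow in the plane and turn it into a vector field that is small only at the violations (Lemma~\ref{lem:field}).
Our network is a union of six order-preserving matchings.
Its drawing can therefore be described by counting functions, which are Lipschitz, in place of pointers.
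As a result, the field is computed by constantly many Lipschitz functions of one variable (Lemma~\ref{lem:circuit}), and its fixed-point equation is a ramp system.

\subsection{Related Work}
Contiguous $\varepsilon$-envy-free allocations can be found with $O(\log(1/\varepsilon))$ bits for three agents~\cite{BN19} and with $O(\log^2(1/\varepsilon))$ bits for four~\cite{HR25}.
Hollender and Rubinstein~\cite{HR25} also proved a $(1/\varepsilon)^{\Omega(1)}$ communication lower bound for four non-monotone agents.
In their construction, the value of an interval encodes a two-dimensional picture as a function of the two endpoints, which an additive valuation cannot do.

In the query model, Br\^anzei and Nisan~\cite{BN22} proved an upper bound of $O(n/\varepsilon)$ and a lower bound of $\Omega(\log(1/\varepsilon))$ for $n\ge3$.
Polylogarithmically many queries suffice for five agents, by Filos-Ratsikas, Hollender, Latifian, and Tyrovolas~\cite{FHLT26} and by Mackenzie and Suzuki~\cite{MS26}.
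The latter also showed that seven additive agents need $(1/\varepsilon)^{\Omega(1)}$ queries, and that the problem is PPAD-complete for thirteen.
For explicit piecewise-constant densities and a growing number of agents, PPAD-completeness is the main result of~\cite{KRS26}.
Plaut and Roughgarden~\cite{PR20} studied communication for indivisible goods without a contiguity requirement.

Communication lower bounds for fixed points and equilibria were developed in~\cite{RW16,BR17,GR18}.
Closest to our Lemma~\ref{lem:flow} is the result of G\"o\"os and Rubinstein~\cite{GR18}, who proved a bound that is linear up to polylogarithmic factors for an end-of-line problem on a bounded-degree graph.
Reducing disjointness to a search problem by hiding a known solution among new ones goes back to Raz and Wigderson~\cite{RW92}, and it underlies the method of critical block sensitivity~\cite{HN12,GP18}.
Our masking of individual arcs is a randomized encoding of AND of the kind used in~\cite{FKN94,GP18}.
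Our network and its mixing analysis are a bipartite variant of the swap-or-not shuffle of Hoang, Morris, and Rogaway~\cite{HMR12}.
Drawing paths in the plane to obtain hard fixed-point instances goes back to~\cite{HPV89,CD09}.

\section{Preliminaries}\label{sec:prelim}
Let $[k]=\{1,\ldots,k\}$, and let $\one[\cdot]$ be the indicator of a condition.
We use $|\cdot|$ both for the length of an interval and for the size of a finite set.

\subsection{Contiguous cake cutting and communication}
Agent $i\in[n]$ holds a density $\rho_i\colon[0,1]\to[0,D]$ with integral $1$, where $D\ge2$ is a constant.
Its value for an interval $F$ is $V_i(F)=\int_F\rho_i$, and we write $\Phi_i(t)=V_i([0,t])$.
A contiguous allocation is described by cuts $0=\theta_0\le\cdots\le\theta_n=1$ and a permutation $\sigma$ of $[n]$.
The $j$th piece is $P_j=[\theta_{j-1},\theta_j]$, and agent $i$ receives $X_i=P_{\sigma(i)}$.
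The same terms apply to unnormalized valuations on a longer interval.

In a \emph{protocol}, the agents share a random string and write bits on a common blackboard.
The output is determined by the blackboard and the random string, and it must be correct with probability at least $2/3$ on every input.
The cost is the largest number of bits written, and local computation is free.
We use the same conventions for two parties, Alice and Bob.
If part of their input is known to both, the output may also depend on that part.

The following upper bound is the usual discretization argument; compare~\cite{BN19,BN22}.

\begin{lemma}\label{lem:upper}
A contiguous $\varepsilon$-envy-free allocation can be found deterministically, in one round, with $2\lceil4(D+1)/\varepsilon\rceil$ bits per agent.
\end{lemma}
\begin{proof}
Let $Q=\lceil4(D+1)/\varepsilon\rceil$.
The integers $\lfloor Q\Phi_i(j/Q)\rfloor$ for $j=0,\ldots,Q$ are nondecreasing from $0$ to $Q$, so agent $i$ can announce their differences in unary with $2Q$ bits.
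Dividing by $Q$ and interpolating linearly gives a distribution function within $(D+1)/Q$ of $\Phi_i$.
Output an envy-free allocation for these rounded valuations.
The true envy is at most $4(D+1)/Q\le\varepsilon$.
\end{proof}

\subsection{Indivisible items on a path}
Here, $m$ items lie on a path, and a contiguous allocation splits them into $n$ possibly empty bundles $X_1,\ldots,X_n$ of consecutive items.
For goods, agent $i$ has a nonnegative additive valuation $\nu_i$, which is \emph{binary} if each good is worth $0$ or $1$.
The allocation is \emph{EF$c$} if, for all $i$ and $j$, deleting at most $c$ goods from $X_j$ leaves a set that agent $i$ values at most $\nu_i(X_i)$.
For chores, $\nu_i$ is a cost, and EF$c$ means that deleting at most $c$ chores from $X_i$ leaves a set that costs agent $i$ at most $\nu_i(X_j)$.

\subsection{Set disjointness and ramp systems}
The only earlier lower bound that we use is the following.

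\begin{theorem}[\cite{KS92,Raz92}]\label{thm:disj}
Suppose that Alice holds $X\subseteq[k]$ and Bob holds $Y\subseteq[k]$, with the promise that $|X\cap Y|\le1$.
Every randomized protocol that decides whether $X\cap Y=\emptyset$ communicates $\Omega(k)$ bits.
\end{theorem}

For $M\ge1$, an \emph{$M$-ramp} is a nondecreasing, $1$-Lipschitz, piecewise-linear function $\R\to[-M,M]$ that is constant on $(-\infty,-M]$ and on $[M,\infty)$.
A \emph{ramp system of scale $M$} consists of a matrix $A\in\Z^{s\times s}$ and $M$-ramps $g_1,\ldots,g_s$ such that
\begin{equation}\label{eq:balance}
 \sum_{v\in[s]}g_v\bigl((Ah)_v\bigr)=0\qquad\text{for all }h\in\R^s.
\end{equation}
Condition~\eqref{eq:balance} serves only to accommodate every sufficiently large number of agents.
Write $g(z)=(g_1(z_1),\ldots,g_s(z_s))$.
A \emph{$\delta$-solution} is a vector $z\in\R^s$ with $\|z-Ag(z)\|_\infty\le\delta$.
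We prove the next theorem in Section~\ref{sec:ramps}.

\begin{theorem}\label{thm:ramps}
There are an integer $s$, a matrix $A\in\Z^{s\times s}$, a constant $\delta\in(0,1]$, and an assignment of each $v\in[s]$ to Alice or Bob with the following property.
If each party is given the ramps assigned to it, then finding a $\delta$-solution of a ramp system with matrix $A$ and scale $M$ requires $\Omega(M/\log M)$ bits of randomized communication.
\end{theorem}

\section{The lower bound for additive cake valuations}\label{sec:cake}
This section derives Theorem~\ref{thm:main} from Theorem~\ref{thm:ramps}.
Fix $s$, $A$, and $\delta$ as in Theorem~\ref{thm:ramps}, and let $g_1,\ldots,g_s$ form a ramp system of scale $M$ with this matrix.
The index sets, the cyclic order, and the price argument follow~\cite[Section~3]{KRS26}.
What changes is that the densities near the cuts are private, the matrix has entries of both signs, and the number of agents is arbitrary.

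\subsection{The construction}\label{sec:construction}
Let
\[
 b=2+2\max_{u,v}|A_{uv}|,\qquad R=2bs,\qquad n_0=(s+1)R,
\]
and fix $n\ge n_0$.
We work on the cake $[0,\Lambda]$, where $B=30nM$ and $\Lambda=nB$.
The \emph{core} $I_j$ is the middle third of $[(j-1)B,jB]$.
Variable $v$ will be read from the cut with index $a_v=vR$.

\paragraph{The sets $S_v$ and the cyclic order.}
Split $[n_0]$ into $s+1$ consecutive bins of $R$ indices, and put $A_{0v}=A_{s+1,v}=0$.
We choose disjoint sets $S_1,\ldots,S_s\subseteq[n_0]$ so that $S_v$ has $b-A_{uv}+A_{u-1,v}$ indices in bin $u$.
Each of these numbers lies between $2$ and $2b-2$, so the sets occupy at most $R-2$ indices of a bin.
We can therefore leave the first index of every bin outside all sets, and put the last index $a_u$ of bin $u$ into $S_u$ for each $u\in[s]$.
Summing over the bins gives
\begin{equation}\label{eq:counts}
 |S_v|=(s+1)b,\qquad |S_v\cap[a_u]|=ub-A_{uv}\qquad(u,v\in[s]).
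\end{equation}

Now list $[n]$ as follows.
For $v=1,\ldots,s$ in turn, write $a_v+1$, then the elements of $S_v\setminus\{a_v\}$, and then $a_v$.
Finish with all unused indices, among which is the index $1$.
Let $\pi(i)$ be the successor of $i$ when the list is read cyclically.
The cycle enters $S_v$ only from $a_v+1$, which is in no set, and leaves it only from $a_v$, to an index in no set.
Moreover, neither $\pi(a_v)$ nor $\pi(a_v+1)$ belongs to $\{a_v,a_v+1\}$.

\paragraph{Valuations.}
The unnormalized valuation $U_i$ has density $1$ everywhere, to which we add \emph{bonuses}.
Every agent $i$ gets extra density $1$ on an interval of length $4M$ centered in $I_{\pi(i)}$.
It also gets extra density $1$ on an interval centered in $I_i$, of length
\[
 4M+g_v(-M)\ \text{ if }i=a_v,\qquad
 4M-g_v(M)\ \text{ if }i=a_v+1,\qquad
 4M\ \text{ otherwise}.
\]
Finally, agents $a_v$ and $a_v+1$ get extra density $g_v'(t-a_vB)$ at each point $t$ of the \emph{window} $J_v=[a_vB-M,a_vB+M]$.

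The core bonuses have lengths between $3M$ and $5M$, so they fit in the cores, and no window meets a core.
Hence, all densities are piecewise constant with values in $[1,2]$.
The total bonus is $8M+g_v(M)$ for agent $a_v$, $8M-g_v(-M)$ for agent $a_v+1$, and $8M$ for the others.
Every interval $F$ thus satisfies
\begin{equation}\label{eq:uniform}
 |F|\le U_i(F)\le|F|+9M.
\end{equation}
Note that $U_{a_v}$ and $U_{a_v+1}$ depend only on $g_v$, and that the remaining valuations depend on no ramp.

\paragraph{The target instance.}
Rescale the cake to $[0,1]$ and normalize each valuation.
Since $\Lambda\le U_i([0,\Lambda])\le2\Lambda$, the resulting densities lie in $[1/2,2]$.
Set
\begin{equation}\label{eq:eps}
 \eta=\frac{\delta}{(1+bs^2)n^2},\qquad
 \varepsilon=\frac{\eta}{2\Lambda}=\frac{\delta}{60(1+bs^2)n^4M}.
\end{equation}
Stretching an $\varepsilon$-envy-free allocation of the normalized instance by the factor $\Lambda$ gives an $\eta$-envy-free allocation for $U_1,\ldots,U_n$.

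\subsection{From allocations to solutions}\label{sec:soundness}
Fix any contiguous $\eta$-envy-free allocation for $U_1,\ldots,U_n$, with cuts $\theta_j$, pieces $P_j$, lengths $\ell_j=|P_j|$, and assignment $\sigma$.
Define
\[
 z_v=\theta_{a_v}-a_vB,\qquad h_v=g_v(z_v)\qquad(v\in[s]).
\]
We show that $z$ is a $\delta$-solution.

\paragraph{Localization.}
We first determine which bonuses fall in which pieces.

\begin{lemma}\label{lem:local}
Each piece $P_j$ contains $I_j$.
The window bonus on $J_v$ contributes $h_v-g_v(-M)$ to $P_{a_v}$, contributes $g_v(M)-h_v$ to $P_{a_v+1}$, and contributes nothing to any other piece.
\end{lemma}
\begin{proof}
Apply~\eqref{eq:uniform} to the envy of an agent holding a shortest piece.
This gives $\max_j\ell_j\le\min_j\ell_j+9M+\eta$.
Since $\eta\le M$ and the lengths average $B$, we get $|\ell_j-B|\le10M$ and $|\theta_j-jB|\le10nM=B/3$ for all $j$.
Thus, $I_j\subseteq P_j$.
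The window $J_v$ lies between $I_{a_v}$ and $I_{a_v+1}$, so it is covered by $P_{a_v}$ and $P_{a_v+1}$.
Integrating $g_v'$ on either side of $z_v$ gives the two contributions.
\end{proof}

\paragraph{Prices.}
Let $o_j=h_v$ if $j\in S_v$, and let $o_j=0$ if $j$ is in no set.
The \emph{price} of $P_j$ is $q_j=\ell_j+o_j$.

\begin{lemma}\label{lem:best}
For every agent $i$, both $j=i$ and $j=\pi(i)$ maximize $U_i(P_j)-q_j$.
\end{lemma}
\begin{proof}
The quantity $U_i(P_j)-q_j$ is the bonus of agent $i$ on $P_j$ minus $o_j$.
Lemma~\ref{lem:local} and the properties of $\pi$ give the following values.
\begin{center}
\begin{tabular}{lcccc}
\toprule
agent $i$ & bonus on $P_i$ & $o_i$ & bonus on $P_{\pi(i)}$ & $o_{\pi(i)}$\\
\midrule
$a_v$ & $4M+h_v$ & $h_v$ & $4M$ & $0$\\
$a_v+1$ & $4M-h_v$ & $0$ & $4M$ & $h_v$\\
any other & $4M$ & $o_i$ & $4M$ & $o_i$\\
\bottomrule
\end{tabular}
\end{center}
In each row, the two pieces give the same difference, and it is at least $3M$.
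Any other piece $P_j$ carries at most a window bonus, which is at most $2M$.
As $|o_j|\le M$, its difference is at most $3M$.
\end{proof}

The next lemma is the summation argument of Kawase, Roy, and Sanpui~\cite{KRS26}.

\begin{lemma}\label{lem:prices}
Any two prices differ by at most $n\eta$.
\end{lemma}
\begin{proof}
For $j\in\{i,\pi(i)\}$, Lemma~\ref{lem:best} gives $q_{\sigma(i)}-q_j\ge U_i(P_{\sigma(i)})-U_i(P_j)\ge-\eta$.
Therefore,
\[
 \max\{0,\,q_{\pi(i)}-q_i\}\le q_{\sigma(i)}-q_i+\eta\qquad(i\in[n]).
\]
The right-hand sides add up to $n\eta$ because $\sigma$ is a permutation.
Following $\pi$ from a cheapest piece to a most expensive one uses each step at most once, so the price rises by at most $n\eta$.
\end{proof}

\paragraph{Decoding.}
Equal prices determine the lengths in terms of $h$, and the counts~\eqref{eq:counts} then determine the cuts.

\begin{lemma}\label{lem:decode}
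We have $\|z-Ag(z)\|_\infty\le\delta$.
\end{lemma}
\begin{proof}
Let $H=\sum_vh_v$, and let $\bar q$ and $\bar o$ be the averages of the $q_j$ and the $o_j$.
Then $\ell_j-B=(q_j-\bar q)-(o_j-\bar o)$.
By~\eqref{eq:counts}, we have $\bar o=(s+1)bH/n$ and $\sum_{j\le a_u}o_j=ubH-(Ah)_u$.
Summing $\ell_j-B$ over $j\le a_u$ and applying Lemma~\ref{lem:prices} yields
\begin{equation}\label{eq:decode}
 \bigl|z_u-(Ah)_u+\kappa_uH\bigr|\le n^2\eta\qquad(u\in[s]),
\end{equation}
where $\kappa_u=ub(1-n_0/n)\in[0,bs]$.

Suppose that $H\ge0$.
Then $z_u\le(Ah)_u+n^2\eta$ for every $u$.
Since the ramps are nondecreasing and $1$-Lipschitz, \eqref{eq:balance} gives
\[
 H=\sum_{u\in[s]}g_u(z_u)\le\sum_{u\in[s]}g_u\bigl((Ah)_u\bigr)+sn^2\eta=sn^2\eta.
\]
If $H\le0$, the reversed inequalities give $H\ge-sn^2\eta$.
In both cases, \eqref{eq:decode} implies $|z_u-(Ah)_u|\le(1+bs^2)n^2\eta=\delta$.
\end{proof}

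\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a sufficiently small $\varepsilon$, define $M=\Theta(1/\varepsilon)$ by~\eqref{eq:eps}.
On a ramp system of scale $M$, the party holding $g_v$ plays agents $a_v$ and $a_v+1$, and Alice plays all remaining agents.
Each party knows the valuations of the agents it plays, so the two can simulate any cake-cutting protocol at no additional cost.
By Lemma~\ref{lem:decode}, every correct output determines a $\delta$-solution.
Theorem~\ref{thm:ramps} shows that $\Omega(M/\log M)$ bits must pass between the two groups.
\end{proof}

\section{The lower bound for ramp systems}\label{sec:ramps}
We now prove Theorem~\ref{thm:ramps}, by way of a search problem on the vertex set $\{0,\ldots,N-1\}$.
Borrowing a term from graph layouts~\cite{HR92}, we call a list of arcs $(u_1,v_1),(u_2,v_2),\ldots$ a \emph{queue} if $u_1<u_2<\cdots$ and $v_1<v_2<\cdots$.

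In the \UV{} problem, both parties know a directed graph together with a partition of its arcs into six queues.
Each party privately colors every arc with $0$, $1$, or $2$.
An arc is \emph{open} if its two colors differ.
A vertex $v$ is \emph{unbalanced} if the number of open arcs leaving $v$ minus the number entering $v$ differs from $\one[v=0]$.
These differences add up to $0$ over all vertices, so an unbalanced vertex exists.
The task is to find one.

\subsection{Finding an unbalanced vertex}
Let $k$ be a positive integer, $W=2k$, and $L=\lceil4\ln(100W)\rceil$.
Our network has layers $0,\ldots,L$, each with the positions $0,\ldots,2W-1$.
Position $x$ of layer $\ell$ is the vertex $2W\ell+x$.
For every $\ell<L$, draw an independent uniform \emph{key} $K_\ell\in\{0,\ldots,W-1\}$.
It partitions layer $\ell$ into the \emph{switches}
\[
 \bigl\{x,\ W+((x+K_\ell)\bmod W)\bigr\}\qquad(0\le x<W).
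\]
Each position of layer $\ell$ has a \emph{straight} arc to the same position of layer $\ell+1$.
It also has a \emph{crossing} arc to layer $\ell+1$, ending at the other position of its switch.

The straight arcs form one queue.
Divide the crossing arcs into four classes, according to the half in which the tail lies and whether $x+K_\ell\ge W$ holds for the switch.
Within a layer, each class is a translation, and later layers have larger tails and larger heads.
Hence, each class is a queue.

Place tokens $0,\ldots,k$ on the vertices $0,\ldots,k$.
Every switch tosses an independent fair coin, which decides whether all tokens at that switch take the straight arcs or the crossing arcs.
The tokens then travel along vertex-disjoint paths to layer $L$.
The following calculation adapts that of~\cite{HMR12}.

\begin{lemma}\label{lem:mix}
Fix two tokens.
Let $\mu_\ell$ and $\mu'_\ell$ be the distributions of their positions in layer $\ell$, conditioned on all keys and on the entire paths of the other $k-1$ tokens.
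Then $\mathbb E\|\mu_L-\mu'_L\|_1\le1/5$.
\end{lemma}
\begin{proof}
Call a position of a layer \emph{free} if none of the other tokens occupies it, and let $\Delta_\ell=\mu_\ell-\mu'_\ell$.
This vector is supported on the free positions and sums to zero.
The conditioning fixes the coins of the switches visited by the other tokens, and it leaves all remaining coins independent and fair.
Thus, a switch with one free position moves the entry of $\Delta_\ell$ to its one free position in the next layer, and a switch with two free positions $x,y$ averages their entries.
The latter lowers the squared norm by $(\Delta_\ell(x)-\Delta_\ell(y))^2/2$.

By this recursion, $\Delta_\ell$ and the free positions of layer $\ell$ depend only on the keys and coins of earlier layers.
In particular, they are independent of $K_\ell$.
Let $Z_0$ and $Z_1$ be the sets of free positions in the two halves of layer $\ell$, each of size at least $W/2$.
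Every pair in $Z_0\times Z_1$ becomes a switch with probability $1/W$.
Given the earlier layers, the expected decrease of the squared norm is therefore
\begin{align*}
 &\frac1{2W}\sum_{x\in Z_0}\sum_{y\in Z_1}\bigl(\Delta_\ell(x)-\Delta_\ell(y)\bigr)^2\\
 &\qquad=\frac1{2W}\Bigl(|Z_1|\sum_{x\in Z_0}\Delta_\ell(x)^2+|Z_0|\sum_{y\in Z_1}\Delta_\ell(y)^2+2\Bigl(\sum_{x\in Z_0}\Delta_\ell(x)\Bigr)^2\Bigr)
 \ge\frac14\|\Delta_\ell\|_2^2.
\end{align*}
It follows that $\mathbb E\|\Delta_L\|_2^2\le2(3/4)^L\le1/(50W)$.
By the Cauchy--Schwarz inequality, $\mathbb E\|\Delta_L\|_1\le\sqrt{2W/(50W)}=1/5$.
\end{proof}

\begin{lemma}\label{lem:flow}
Every randomized protocol for \UV{} on $N$ vertices communicates $\Omega(N/\log N)$ bits.
\end{lemma}
\begin{proof}
Take the largest $k$ with $2W(L+1)\le N$, so that $k=\Theta(N/\log N)$, and leave the surplus vertices isolated.
Let $X,Y\subseteq[k]$ be as in Theorem~\ref{thm:disj}.
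The parties build an instance without communicating, using shared randomness that is independent of the random string of the given protocol.

They draw the keys, the coins, and a uniform permutation $\tau$ of $\{0,\ldots,k\}$, and set $t=\tau(0)$.
The sixth queue consists of \emph{return} arcs, which join the final vertices of the $k$ tokens other than $t$, in increasing order, to the vertices $1,\ldots,k$.
They first color the arcs as follows.
\begin{itemize}[leftmargin=*]
 \item On the path of token $\tau(j)$ for $j\in[k]$, Alice uses $0$ if $j\in X$ and $1$ otherwise, and Bob uses $0$ if $j\in Y$ and $2$ otherwise.
 \item On the return arcs, Alice uses $1$ and Bob uses $2$.
 \item On all other arcs, both use $0$.
\end{itemize}
Then, independently for each arc, they apply a common uniform permutation of $\{0,1,2\}$ to its two colors.
An open arc now has a uniform pair of distinct colors, and any other arc has a uniform pair of equal colors.
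So, given the graph and the set of open arcs, the colors carry no further information.
The parties run the protocol and \emph{accept} if it outputs $t$.

Suppose that $X\cap Y=\emptyset$.
The open arcs are the return arcs and the paths of all tokens except $t$.
Then $t$ is the only unbalanced vertex, also when $t=0$, and the parties accept with probability at least $2/3$.

Suppose that $X\cap Y=\{j\}$, and let $t'=\tau(j)$.
Now the path of $t'$ is not open either.
Condition on the keys, on the unordered pair $\{t,t'\}=\{i,i'\}$, and on the paths of the other tokens.
Let $\mu_L$ and $\mu'_L$ be as in Lemma~\ref{lem:mix} for the tokens $i$ and $i'$.
Under this conditioning, the event $t=i$ has probability $1/2$ and is independent of the coins.
The graph and its open arcs are determined by the final position of $t'$, so the output is a randomized function of that position.
The position has distribution $\mu'_L$ if $t=i$ and $\mu_L$ if $t=i'$.
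Hence, the conditional probability of acceptance is
\[
 \tfrac12\Pr_{\mu'_L}[\text{output}=i]+\tfrac12\Pr_{\mu_L}[\text{output}=i']\le\tfrac12+\tfrac14\|\mu_L-\mu'_L\|_1.
\]
By Lemma~\ref{lem:mix}, the parties accept with probability at most $11/20$.

Since $11/20<2/3$, a constant number of independent repetitions decides disjointness.
Theorem~\ref{thm:disj} gives the bound $\Omega(k)$.
\end{proof}

\subsection{A planar vector field}
Fix an instance of \UV{}.
For $(x,y)\in\Z^2$, the \emph{tile} $(x,y)$ is the square $[x,x+1]\times[y,y+1]$.
We define a flow between adjacent tiles.
Each open arc $(u,v)$ sends one unit from tile $(u,u)$ along its row to tile $(v,u)$, and from there along the column to tile $(v,v)$.
In addition, a quarter of a unit flows from infinity into tile $(0,0)$ along each of the four half-lines of tiles that start there.

Call a tile \emph{bad} if its net inflow is nonzero, and \emph{good} otherwise.
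The bad tiles are exactly the tiles $(v,v)$ with $v$ unbalanced.
At most six arcs travel along any row or column, so the net flow through each side of a tile is at most $7$ in absolute value.

We turn this flow into a map $E\colon\R^2\to\R^2$ in three steps.
\begin{enumerate}[label=(\roman*),leftmargin=*]
 \item At a lattice point $(x,y)$, let $E=(\pm1,\pm1)/\sqrt2$.
 The first sign is positive exactly when $x\le0$, and the second exactly when $y\le0$.
 \item Along a side of a tile, traversed counterclockwise around the tile, let $E$ rotate at constant speed through the angle $2\pi\psi$, where $\psi$ is the net inflow through that side.
 The two tiles sharing the side prescribe the same values, because both the direction and the sign of $\psi$ are reversed.
 The rule agrees with~(i): the arcs contribute whole turns, and the quarter units contribute the quarter turns between adjacent quadrants.
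 \item Around a good tile, the total rotation is zero.
 On its boundary, we can thus write $E=(\cos2\pi\varphi,\sin2\pi\varphi)$ for a continuous real function $\varphi$ that is affine on each side.
 Extend $\varphi$ bilinearly to the tile, and define $E$ there by the same formula.
 Both partial derivatives of $\varphi$ are at most $7$ in absolute value.
 In the interior of a bad tile, let $E=0$.
\end{enumerate}
A crossing of two arcs needs no special treatment, since flow is conserved there.

For $\zeta\in\Z^2$, let $e(\zeta)=E(\zeta/100)$, and let $G\colon\R^2\to\R^2$ interpolate $e$ bilinearly on each unit lattice square.
Let $\Pi$ be the projection of $\R$ onto $[-100,100(N+1)]$, applied to vectors coordinatewise, and let $\mathcal Q=[-100,100(N+1)]^2$.

\begin{lemma}\label{lem:field}
If $p\in\mathcal Q$ and $\|p-\Pi(p+G(p))\|_\infty\le1/2$, then $\lfloor p_1/100\rfloor$ is an unbalanced vertex.
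\end{lemma}
\begin{proof}
Take any tile $(x,y)$ with $-1\le x,y\le N$ that contains $p/100$.
Then $G(p)$ is a convex combination of the values of $E$ at the corners of a square of side $1/100$ inside this tile.

Suppose that $x=-1$.
No arc visits the tile, the tile is good, and we can take $|\varphi|\le1/8$ on it.
Hence, $1/\sqrt2\le G_1(p)\le1$.
Since $p_1\le0$, the projection leaves $p_1+G_1(p)$ unchanged, which contradicts the hypothesis.
The cases $x=N$, $y=-1$, and $y=N$ are excluded in the same way, because there too the inward component of $G(p)$ is at least $1/\sqrt2$.

Thus, $0\le x,y\le N-1$.
The projection has no effect, and so $\|G(p)\|_2\le1/\sqrt2$.
If the tile were good, the values of $\varphi$ at the corners of the small square would be within $7/100$ of the value at its center.
Taking the inner product of $G(p)$ with the value of $E$ at the center would give $\|G(p)\|_2\ge\cos(14\pi/100)>0.9$.
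So every such tile is bad, and in particular the tile $(\lfloor p_1/100\rfloor,\lfloor p_2/100\rfloor)$ is bad.
\end{proof}

\subsection{From the field to a ramp system}
A \emph{circuit} has nodes $y_1,\ldots,y_d$, of which $y_1,y_2$ are the inputs and $y_{d-1},y_d$ are the outputs.
For $j\ge3$, it computes
\[
 y_j=\gamma_j\Bigl(\sum_{i<j}w_{ji}y_i\Bigr),
\]
where the weights $w_{ji}$ are integers and the \emph{gate} $\gamma_j$ is a function $\R\to\R$.

\begin{lemma}\label{lem:circuit}
The map $G$ is computed by a circuit in which every gate is $\lambda$-Lipschitz, satisfies $|\gamma_j(0)|\le\lambda$, and is known to one of the parties.
The integer $\lambda\ge1$, the size $d$, the weights, and the party that knows each gate depend neither on $N$ nor on the instance.
\end{lemma}
\begin{proof}
A \emph{test} is a function on $\Z^2$ of the form $\zeta\mapsto T(r(\zeta_1)-r'(\zeta_2))$.
Here, $T\colon\Z\to\{0,1\}$ is arbitrary, $r,r'\colon\Z\to\Z$ are $1$-Lipschitz with $|r(0)|,|r'(0)|\le1$, and one party knows all three functions.
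Every Boolean function of a single coordinate that is known to one party is a test.
We first show that $e(\zeta)$ is a fixed function of a constant number of tests.

For one queue, let $r_{\mathrm{out}}(y)$ count its tails that are at most $y$, and let $r_{\mathrm{in}}(x)$ count its heads that are at most $x$.
Both functions are $1$-Lipschitz.
Because the queue preserves order, its contribution to the flow from tile $(x,y)$ to tile $(x+1,y)$ is
\[
 \one[y\text{ is the tail of an open arc of the queue}]\cdot\bigl(\one[x\ge y]-\one[r_{\mathrm{in}}(x)\ge r_{\mathrm{out}}(y)]\bigr).
\]
Its contribution to the flow from tile $(x,y)$ to tile $(x,y+1)$ is
\[
 \one[x\text{ is the head of an open arc of the queue}]\cdot\bigl(\one[r_{\mathrm{out}}(y)\ge r_{\mathrm{in}}(x)]-\one[y\ge x]\bigr).
\]
In each product, the first factor is determined by six bits, one per party and color, which say whether the arc exists and has that color for that party.
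Now substitute $x=\lfloor\zeta_1/100\rfloor$ or this number minus one, and likewise for $y$.
These substitutions are $1$-Lipschitz on $\Z$, so the six bits and the comparisons all become tests.

Consequently, a constant number of tests, including tests for the signs of the tile coordinates, determine the flows through the four sides of the tile $(\lfloor\zeta_1/100\rfloor,\lfloor\zeta_2/100\rfloor)$ and the values of $E$ at its corners.
Further tests determine $\zeta_1$ and $\zeta_2$ modulo $100$.
Together, these tests $t_1,\ldots,t_J$ determine $e(\zeta)$ by a rule that does not depend on the instance.
Thus, each coordinate of $e(\zeta)$ is a fixed function, with values in $[-1,1]$, of the integer $\sum_i2^it_i(\zeta)$.
Extend all the functions of one integer variable in this description to $\R$ by linear interpolation.
They become $2$-Lipschitz gates, and we obtain a circuit of constant size for a map $\tilde e\colon\R^2\to[-1,1]^2$ that equals $e$ on $\Z^2$.

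It remains to interpolate.
For $a\in\{0,1,2\}$, let $\omega_a(\xi)=\max\{0,1-\operatorname{dist}(\xi,a+3\Z)\}$.
Let $\rd_a(\xi)$ be the point of $a+3\Z$ within distance $1$ of $\xi$ when there is one, and extend $\rd_a$ linearly across the gaps.
This function is $3$-Lipschitz.
Whenever $\omega_a(\xi)>0$, the integer $\rd_a(\xi)$ has weight $\omega_a(\xi)$ in linear interpolation at $\xi$.
Therefore,
\[
 G(p)=\sum_{a,a'\in\{0,1,2\}}\omega_a(p_1)\,\omega_{a'}(p_2)\,\tilde e\bigl(\rd_a(p_1),\rd_{a'}(p_2)\bigr).
\]
All factors lie in $[-1,1]$.
For such numbers, $\alpha\beta=\gamma(\alpha+\beta)-\gamma(\alpha-\beta)$ with the $1$-Lipschitz gate $\gamma(\xi)=\min\{\xi^2/4,1\}$.
Sums use the identity gate, and the circuit is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramps}]
Consider the circuit of Lemma~\ref{lem:circuit}.
On inputs from $\mathcal Q$, the arguments of all gates are $O(N)$, by induction over the nodes.
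Given a large $M$, we can thus choose $N=\Theta(M)$ so that these arguments, and the coordinates of all points of $\mathcal Q$, lie in $[-M/2,M/2]$.
We reduce \UV{} on $N$ vertices to a ramp system of scale $M$.

Feed the outputs back to the inputs by setting $\gamma_1=\gamma_2=\Pi$ and completing the weights to a matrix $w\in\Z^{d\times d}$ with
\[
 (wy)_1=y_1+y_{d-1},\qquad(wy)_2=y_2+y_d.
\]
Write $\langle\xi\rangle$ for the projection of $\xi$ onto $[-M/2,M/2]$.
Let $\delta\in(0,1]$ be a constant to be chosen below.
By interpolating on a fine grid, choose a $\lambda$-Lipschitz piecewise-linear function $\tilde\gamma_j$ within $\delta$ of $\gamma_j$ on $[-M/2,M/2]$.
The party that knows $\gamma_j$, say Alice for $j\le2$, holds the three functions
\[
 g_j^\pm(\xi)=\frac12\Bigl(\langle\xi\rangle\pm\frac{\tilde\gamma_j(\langle\xi\rangle)}{\lambda}\Bigr),\qquad g_j^0(\xi)=\langle\xi\rangle.
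\]
They are nondecreasing, $1$-Lipschitz, and at most $M/2+1\le M$ in absolute value, so they are $M$-ramps.

Let $s=3d$, and index the coordinates by $[d]\times\{+,-,0\}$.
For $h\in\R^s$, put $y_j=\lambda(h_j^+-h_j^-)$, and define the integer matrix $A$ by
\[
 (Ah)_j^+=(Ah)_j^-=(wy)_j,\qquad(Ah)_j^0=-(wy)_j.
\]
This matrix is independent of $M$ and of the instance.
Condition~\eqref{eq:balance} holds because $g_j^+(\xi)+g_j^-(\xi)+g_j^0(-\xi)=0$.

Let $z$ be a $\delta$-solution, and let $y$ correspond to $h=g(z)$.
Both $z_j^+$ and $z_j^-$ are within $\delta$ of $(wy)_j$, and hence
\begin{equation}\label{eq:gate}
 \bigl|y_j-\gamma_j\bigl(\langle(wy)_j\rangle\bigr)\bigr|\le(2\lambda+1)\delta\qquad(j\in[d]).
\end{equation}
Set $p=(\Pi(z_1^+),\Pi(z_2^+))\in\mathcal Q$.
For $i=1,2$, we have $|p_i-\Pi((wy)_i)|\le\delta$.
Since $\Pi(\langle\xi\rangle)=\Pi(\xi)$, \eqref{eq:gate} gives $|y_i-p_i|=O(\delta)$.

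Let $y_j^*$ be the value of node $j$ when the circuit is evaluated exactly on $p$.
The exact arguments lie in $[-M/2,M/2]$, so applying $\langle\cdot\rangle$ does not increase the distance to them.
Induction on $j$ using~\eqref{eq:gate} now gives $|y_j-y_j^*|=O(\delta)$ for all $j$.
In particular, $((wy)_1,(wy)_2)$ is within $O(\delta)$ of $p+G(p)$, and so
\[
 \|p-\Pi(p+G(p))\|_\infty=O(\delta).
\]
The hidden constant depends only on $\lambda$, $d$, and $w$.
Fix $\delta$ so that this bound is at most $1/2$.
By Lemma~\ref{lem:field}, the vertex $\lfloor\Pi(z_1^+)/100\rfloor$ is unbalanced.
Neither the construction nor the decoding uses communication, and Lemma~\ref{lem:flow} gives the bound $\Omega(M/\log M)$.
\end{proof}

\section{Indivisible goods}\label{sec:discrete}
The discretizations in~\cite{GHS20,KRS26} sort the quantiles of all agents together, which would itself require communication.
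We use a public grid, so that each agent can discretize its own valuation alone.

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Take a cake instance with densities at most $2$.
Identify good $j$ with the interval $[(j-1)/m,j/m]$, and let its value to agent $i$ be
\[
 \Bigl\lfloor\frac m2\,\Phi_i\Bigl(\frac jm\Bigr)\Bigr\rfloor-\Bigl\lfloor\frac m2\,\Phi_i\Bigl(\frac{j-1}m\Bigr)\Bigr\rfloor\in\{0,1\}.
\]
If a bundle $X$ of consecutive goods corresponds to the interval $Y$, the sum telescopes and gives $|\nu_i(X)-\frac m2V_i(Y)|<1$.
For binary valuations, EF$c$ implies $\nu_i(X_j)-\nu_i(X_i)\le c$.
The corresponding intervals therefore satisfy
\[
 V_i(Y_j)-V_i(Y_i)\le\frac{2(c+2)}m\le\frac{6c}m.
\]
Apply Theorem~\ref{thm:main} with $\varepsilon=6c/m$.
\end{proof}

\section{Extension to chores}\label{sec:chores}
For a divisible chore, agent $i$ has a normalized additive cost $C_i$, and $\varepsilon$-envy-freeness means $C_i(X_i)\le C_i(X_j)+\varepsilon$ for all $i,j$.
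We pass from values to costs by the transformation used in~\cite{KRS26}.

\begin{proposition}\label{prop:chores}
With a possibly larger constant $n_0$, Theorem~\ref{thm:main} holds for a divisible chore with cost densities in $[1/2,2]$, and Theorem~\ref{thm:discrete} holds for indivisible chores with binary costs.
\end{proposition}
\begin{proof}
Run the construction of Section~\ref{sec:construction} with two changes.
First, use $-2A$ in place of $A$ to define $b$, $R$, $n_0$, and the sets.
Second, put the $r=n-n_0$ surplus indices before the bins, so that $a_u=r+uR$.
Then $|S_v|=(s+1)b$ and $|S_v\cap[a_u]|=ub+2A_{uv}$.
Give agent $i$ the cost $C_i(F)=3|F|-U_i(F)$.
Its density lies in $[1,2]$, so normalization and the choice of $\eta$ and $\varepsilon$ work as before.

In an $\eta$-envy-free allocation, the envy of an agent holding a longest piece gives $2\max_j\ell_j-9M\le2\min_j\ell_j+\eta$.
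Hence, Lemmas~\ref{lem:local} and~\ref{lem:best} remain valid.
For the prices $q'_j=o_j-2\ell_j$, we have $-C_i(P_j)-q'_j=U_i(P_j)-q_j$.
The proof of Lemma~\ref{lem:prices}, applied to $-C_i$, shows that these prices differ by at most $n\eta$.
Now $\ell_j-B=\frac12(o_j-\bar o)-\frac12(q'_j-\bar q')$, where the bars denote averages, and
\[
 \sum_{j\le a_u}(o_j-\bar o)=2(Ah)_u-\frac{b(s+1-u)r}{n}\,H.
\]
Thus, \eqref{eq:decode} holds with $\kappa_u=b(s+1-u)r/(2n)\in[0,bs]$.
The rest of the proofs of Lemma~\ref{lem:decode} and Theorem~\ref{thm:main} is unchanged.

For indivisible chores, round the cumulative costs as in Section~\ref{sec:discrete}.
With binary costs, EF$c$ implies $\nu_i(X_i)-\nu_i(X_j)\le c$, which again bounds the envy on the intervals by $6c/m$.
\end{proof}

\section{Concluding remarks}
For every fixed $n\ge n_0$, the communication complexity of contiguous $\varepsilon$-envy-freeness lies between $\Omega(1/(\varepsilon\log(1/\varepsilon)))$ and $O(1/\varepsilon)$.
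We have not closed the logarithmic gap.
It comes entirely from the depth of the switching network, so an $\Omega(N)$ lower bound for \UV{} would give the exact order $\Theta(1/\varepsilon)$.

The smallest number of agents for which polylogarithmic communication fails remains unknown.
It is at least six.
Indeed, a query to the rounded valuations of Lemma~\ref{lem:upper} can be answered with $O(\log(1/\varepsilon))$ bits, so the five-agent algorithms of~\cite{FHLT26,MS26} yield polylogarithmic protocols.
It would be interesting to know whether seven agents, which suffice for a polynomial query lower bound~\cite{MS26}, also suffice for communication.

Finally, our argument does not cover perfect allocations, in which every agent values every share at nearly $1/n$.
For two agents, this is a medium problem~\cite{BN19}.
We leave open whether it needs polynomial communication for some fixed $n\ge3$ when $n(n-1)$ cuts are allowed.

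\end{document}
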